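# An efficient approximation scheme for entrywise ℓ_p low-rank approximation, for all 0 ≤ p < ∞

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that rank-$k$ approximation in the entrywise $\ell_p$ measure reduces, in near-linear time and up to a factor $1+\varepsilon$, to a weighted submatrix with $\mathrm{poly}(k/\varepsilon)$ rows and columns. This holds for every fixed $0\le p<\infty$, and for $p=0$ over every field. It gives a $(1+\varepsilon)$-approximation of rank at most $k$ in time $2^{\mathrm{poly}(k/\varepsilon)}$ times near-linear. For $p=0$ over the reals, the best previous time was $n^{2^{\mathrm{poly}(k/\varepsilon)}}$. For $p>2$ other than even integers, no approximation scheme was known. We also approximate matrix rigidity within $\mathrm{poly}(k)$ in polynomial time, without increasing the rank. For $p=\infty$ we show that no approximation scheme exists unless P = NP.

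## 1. Introduction

For $p>0$, let $\mathbb F=\mathbb R$ and $\varphi(x)=|x|^p$. For $p=0$, let $\mathbb F$ be any field and $\varphi(x)=\mathbf 1[x\ne0]$. Given $A\in\mathbb F^{m\times n}$ and $k\ge1$, we want to approximate
$$\mathrm{OPT}=\min_{\operatorname{rank}L\le k}\ \sum_{i,j}\varphi(A_{ij}-L_{ij}).$$
For $p=0$ this is matrix rigidity, or robust PCA. It is NP-hard even for $k=1$ [GV].

Throughout, $p$ is fixed, and constants and the degrees of polynomials may depend on $p$. In algorithmic statements $p$ is rational, and $\tau$ bounds the bit length of each input number.

### Previous results

For $p=0$ over $\mathbb R$, Bringmann, Kolev and Woodruff [BKW] gave an $O(k^2)$-approximation in time $n^{O(k)}\mathrm{poly}(m)$. In polynomial time they obtained ratio $O(k^2\log(n/k))$, with the rank relaxed to $O(k\log(n/k))$. To our knowledge, the best $(1+\varepsilon)$-approximations of rank at most $k$ found since then are the following.

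| Case | Running time | Source |
|---|---|---|
| $p=0$, over $\mathbb R$ | $(mn)^{2^{\mathrm{poly}(k/\varepsilon)}}\mathrm{poly}(\tau)$ | Cohen-Addad et al. [CFG] |
| $p=0$, over $\mathbb F_2$ | $(1/\varepsilon)^{2^{O(k)}/\varepsilon^2}mn$, or $(mn)^{\mathrm{poly}(k/\varepsilon)}$ | Ban et al. [BBB], Fomin et al. [FGL] |
| $0<p<2$ | $(mn)^{\mathrm{poly}(k/\varepsilon)}$, for polynomially bounded integers | [BBB] |
| even $p>2$ | $(mn)^{\mathrm{poly}(k/\varepsilon)}$, for polynomially bounded integers | Anderson, Bakshi, Hopkins [ABH] |
| other $p>2$ | none known; ratio $3+\varepsilon$ in norm | [BBB] |

Time $2^{\mathrm{poly}(k/\varepsilon)}\mathrm{poly}(mn)$ was known with a larger output rank: $3k$ for $1\le p<2$ [MW], and $O(k\log(mn)/\varepsilon)$ over $\mathbb F_2$ [VVWZ].

Cohen-Addad et al. note that their algorithm is doubly exponential and not fixed-parameter tractable. They call improving it the main question arising from their work. Anderson, Bakshi and Hopkins leave odd $p$ open.

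### New results

**Theorem 1 (approximation scheme).** Fix $p\in[0,\infty)$. Given $A\in\mathbb Q^{m\times n}$, $k$ and $\varepsilon\in(0,1)$, a randomized algorithm outputs a real matrix of rank at most $k$ whose cost is at most $(1+\varepsilon)\mathrm{OPT}$ with probability at least $0.9$. Its running time is
$$2^{\mathrm{poly}(k/\varepsilon)}\cdot mn\cdot\mathrm{poly}(\tau,\log mn).$$
For $p>0$ the output is rational. For $p=0$ its entries lie in one number field of degree $2^{\mathrm{poly}(k/\varepsilon)}$. For $p=0$ the same guarantee and time hold over $\mathbb C$ and over every fixed finite field.

**Theorem 2 (rigidity in polynomial time).** Let $p=0$ and let $\mathbb F$ be any field. Using $mn\cdot\mathrm{poly}(k,\log mn)$ operations, a randomized algorithm finds, with probability at least $0.9$, a matrix of rank at most $k$ and cost at most $\mathrm{poly}(k)\cdot\mathrm{OPT}$. On rational inputs its bit complexity is polynomial.

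Both follow from a structural theorem. An *instance* consists of rows $a_1,\dots,a_m\in\mathbb F^n$, positive row weights $w_i$ and positive column weights $z_j$. For a linear subspace $V\subseteq\mathbb F^n$, put
$$N(x)=\sum_jz_j\varphi(x_j),\qquad D(a,V)=\min_{v\in V}N(a-v),\qquad \mathrm{cost}(V)=\sum_iw_iD(a_i,V).$$
Thus entry $(i,j)$ has weight $w_iz_j$, and $\mathrm{OPT}=\min_{\dim V\le k}\mathrm{cost}(V)$.

**Theorem 3 (strong coresets).** For every instance, every $k$ and every $\varepsilon\in(0,1)$, there are weights $w_i'\ge0$, only $\mathrm{poly}(k/\varepsilon)$ of them nonzero, such that
$$\sum_iw_i'D(a_i,V)=(1\pm\varepsilon)\,\mathrm{cost}(V)\qquad\text{for all }V\text{ with }\dim V\le k.$$
They can be found with probability at least $0.99$ in time $mn\cdot\mathrm{poly}(k/\varepsilon,\tau,\log mn)$.

The size does not depend on $m$, $n$, the weights or the field. The known strong coresets for "$\ell_p$ subspace approximation" [WY, LMW] concern $p$-th powers of *Euclidean* distances, where the nearest point of $V$ is given by a linear projection. No such formula is available here.

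We have not optimized the degrees of the polynomials. Section 6 gives lower bounds.

### Method and credit

The main step is a covering bound, independent of $n$, for the vectors $(w_iD(a_i,V))_i$ as $V$ varies. Write $A$ as a low-rank matrix plus a residual $E$. For any one $V$, most of these distances can be estimated from a few random columns, but the sampling distribution depends on $V$.

We compare that distribution with a single distribution $\nu$ determined by $E$. Columns much likelier than under $\nu$ carry little of $E$, so $E$ can be erased there and their identities forgotten. The other columns can be drawn by rejection sampling from one small pool, shared by all $V$.

We also use several known ideas:

- repeated halving [CLM] and blockwise reduction [HM];
- bounding the influence of a row through a crude solution [VX];
- the random-subset argument of [CGK, BKW];
- ignoring very large residual entries [MMWY];
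- rejection sampling from shared randomness [HJMR];
- reducing both rows and columns [VVWZ].

## 2. Preliminaries

Let $q=\max(1,p)$. The function $N^{1/q}$ satisfies the triangle inequality, and $\varphi$ is multiplicative. Hence
$$N\Big(\sum_{l=1}^sc_lx_l\Big)\le s^{q-1}\sum_{l=1}^s\varphi(c_l)N(x_l).\tag{1}$$
The same holds with $\varphi$ or $D(\cdot,V)$ in place of $N$.

Over an abstract field, time counts field operations and zero tests. For $p>0$, sums of $p$-th powers are used only to rank candidates and set scales. We evaluate them to relative precision $O(\varepsilon)$, which affects only constants.

Given vectors $b_i$ with weights $w_i>0$, an *$\alpha$-spanner* is an index set $S$ such that $(b_l)_{l\in S}$ is a basis of their span and
$$b_i=\sum_{l\in S}c_{il}b_l\qquad\text{with}\qquad w_i\varphi(c_{il})\le\alpha w_l\quad\text{for all }i,l.$$

**Lemma 4** (cf. [AK]). A 1-spanner exists, and a 2-spanner can be found in polynomial time.

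*Proof.* Fix coordinates on the span, and give a basis $S$ the value $\varphi(\det(b_l)_{l\in S})\prod_{l\in S}w_l$. Replacing $l$ by $i$ multiplies the value by $w_i\varphi(c_{il})/w_l$. So a maximizer is a 1-spanner. To find a 2-spanner, make replacements as long as one more than doubles the value. The logarithm of the ratio of any two nonzero values is polynomial in the input size. ∎

**Lemma 5** (Auerbach bases). Every subspace $X\subseteq\mathbb F^n$ has a basis $x_1,\dots,x_d$ such that $\varphi(\alpha_l)N(x_l)\le N(y)$ whenever $y=\sum_l\alpha_lx_l$. For $p>0$ we may take $N(x_l)=1$.

*Proof.* For $p=0$, take a basis minimizing $\sum_lN(x_l)$. If $\alpha_l\ne0$, then $y$ can replace $x_l$, so $N(x_l)\le N(y)$. For $p>0$, maximize $|\det(x_1,\dots,x_d)|$ subject to $N(x_l)=1$, and compare with the tuple in which $y/N(y)^{1/p}$ replaces $x_l$. ∎

We need three further facts.

**(F1) Zero patterns** [RBG]. Over any field, $h$ polynomials of degree at most $d$ in $v$ variables have at most $\binom{hd+v}{v}\le(hd+1)^v$ zero patterns.

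**(F2) Uniform convergence.** Suppose a class of functions with values in $[-H,H]$ has at most $\Pi$ restrictions to any $t$ points. For $t$ independent samples, the expected supremum over the class of $|\text{sample mean}-\text{mean}|$ is at most $2H\sqrt{2\ln(2\Pi)/t}$. This is symmetrization followed by the maximal inequality for finitely many Rademacher sums.

**(F3) Quantization.** Let $Q_{\gamma,R}(x)$ be $x$ rounded toward zero to a multiple of $\gamma$ if $|x|\le R$, and $0$ otherwise. For fixed $f\in\mathbb R^M$, the vector $(Q_{\gamma,R}(\omega f_i))_i$ takes at most $M(R/\gamma+2)$ values as $\omega$ ranges over $(0,\infty)$. Indeed, each coordinate is constant on each of at most $R/\gamma+2$ intervals, and we take the common refinement.

## 3. A covering bound independent of the number of columns

In this section $I$ is a set of $M$ rows, written as $a_i=b_i+e_i$. All $b_i$ lie in a subspace $B$, and $\dim B+k\le r$.

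Call a pair $(V,\Lambda)$, with $\dim V\le k$ and $\Lambda>0$, *admissible* if
$$w_iN(e_i)\le\Lambda\quad\text{and}\quad w_iD(a_i,V)\le\Lambda\qquad\text{for all }i\in I.$$
Its *profile* is the vector $g\in[0,1]^I$ with $g_i=w_iD(a_i,V)/\Lambda$. Write $\|g\|=\frac1M\sum_i|g_i|$.

**Proposition 6.** For $0<\delta\le1$, there is a set $\mathcal N$ of profiles such that every profile is within distance $\delta$ of $\mathcal N$, and
$$\ln|\mathcal N|\le(2r/\delta)^{C_0}\ln(2M).$$
The constant $C_0$ depends only on $p$.

For $p>0$ we assume in this section that all weights are 1. To arrange this, multiply the $(i,j)$ entries of $a,b,e$ by $(w_iz_j)^{1/p}$, and coordinate $j$ of $B$ and $V$ by $z_j^{1/p}$. The set of profiles does not change.

For an admissible pair, define
$$\mu_{ij}=w_iz_j\varphi(e_{ij})/\Lambda,\qquad\kappa_i=\sum_j\mu_{ij}\le1.$$
Also put $\psi(e,y)=\varphi(e+y)-\varphi(e)$.

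The next lemma writes each $g_i-\kappa_i$, approximately, as a minimum of averages of bounded functions.

**Lemma 7.** Let $0<\eta<1$. There is $H=\mathrm{poly}(r/\eta)\ge1$ with the following property. To each admissible pair one can assign a distribution $\pi$ on $[n]$, nonempty sets $Y_i$, and functions $h_i:[n]\times\mathbb F\times Y_i\to[-H,H]$ such that:

**(a)** $\big|g_i-\kappa_i-\min_{y\in Y_i}\sum_j\pi_jh_i(j,e_{ij},y)\big|\le2\eta$ for all $i$.

**(b)** $\pi_j\,|h_i(j,e_{ij},y)-h_i(j,0,y)|\le H\mu_{ij}$ for all $i,j,y$.

**(c)** For fixed $i$ and fixed pairs $(j_s,f_s)\in[n]\times\mathbb F$, $s\le t$, the vector $(h_i(j_s,f_s,y))_{s\le t}$ takes at most $(t+1)^H$ values as $y$ varies.

**(d)** For fixed vectors $f_1,\dots,f_t\in\mathbb F^I$, the vector
$$\Big(\min_{y\in Y_i}\frac1t\sum_{s=1}^th_i(j_s,f_{s,i},y)\Big)_{i\in I}\tag{2}$$
takes at most $(2M)^{Ht^2}$ values as both the admissible pair and the indices $j_1,\dots,j_t$ vary.

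### Proof of Lemma 7 for p = 0

Let $x_1,\dots,x_d$, with $d\le r$, be the basis of $B+V$ from Lemma 5. Define
$$\pi_j=\frac1{d+1}\Big(\frac1n+\sum_l\frac{z_j\varphi(x_{lj})}{N(x_l)}\Big),\qquad\omega_j=\frac{z_j}{\Lambda\pi_j},$$
$$T_i=\{l:w_iN(x_l)\le2\Lambda\},\qquad Y_i=(b_i+V)\cap\operatorname{span}\{x_l:l\in T_i\}.$$

If $v\in V$ is nearest to $a_i$, then $y=b_i-v$ satisfies $w_iN(y)\le2\Lambda$. By Lemma 5, $y\in Y_i$. Therefore
$$g_i=\kappa_i+\min_{y\in Y_i}\sum_j\pi_j\,w_i\omega_j\,\psi(e_{ij},y_j).$$
A term of this sum vanishes unless $y_j\ne0$. In that case $x_{lj}\ne0$ for some $l\in T_i$, so
$$w_i\omega_j\le(d+1)\,w_iN(x_l)/\Lambda\le2(r+1).$$

Put $Q=Q_{\eta,\,2(r+1)}$ and $h_i(j,e,y)=Q(w_i\omega_j)\,\psi(e,y_j)$. Since $|\psi|\le1$, these functions are bounded by $2(r+1)$ and (a) holds. The left side of (b) is at most $2\pi_jw_i\omega_j\varphi(e_{ij})=2\mu_{ij}$. The vector in (c) is determined by the zero pattern of $t$ affine functions on $B+V$, so (F1) gives at most $(t+1)^r$ values.

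For (d), call $Z\subseteq[t]$ *feasible for $i$* if some $y\in Y_i$ satisfies $f_{s,i}+y_{j_s}=0$ for all $s\in Z$. Since $Q(w_i\omega_j)\ge0$, coordinate $i$ of (2) equals
$$\frac1t\Big(\min_{Z\text{ feasible for }i}\ \sum_{s\notin Z}Q(w_i\omega_{j_s})-\sum_sQ(w_i\omega_{j_s})\varphi(f_{s,i})\Big).$$
We count the data that determine these expressions.

*The coefficients.* By (F3), for each $s$ the vector $(Q(w_i\omega_{j_s}))_i$ has $O(Mr/\eta)$ possible values.

*The sets $T_i$.* For each $l$, the set $\{i:l\in T_i\}$ is defined by a threshold on $w_i$. So $d$ and $(T_i)_i$ have at most $(r+1)(M+1)^r$ possible values.

*Feasibility.* Fix $d$ and $(T_i)_i$. Let $c_i$ be the coordinate vector of $b_i$ in a fixed basis of $B$. Let the matrices $P$ and $P'$ express that basis, and $k$ vectors spanning $V$, in the basis $(x_l)$. Put $\xi_s=(x_{l,j_s})_l$. Then $Z$ is feasible for $i$ exactly when the following system in $u\in\mathbb F^k$ is solvable:
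$$(Pc_i+P'u)_l=0\quad(l\notin T_i),\qquad f_{s,i}+\langle\xi_s,Pc_i+P'u\rangle=0\quad(s\in Z).$$
For each $i$, these are subsystems of one system with a $(d+t)\times(k+1)$ augmented matrix. Their solvability is determined by which minors of that matrix vanish.

Over all $i$ there are at most $M2^{2r+t+1}$ such minors. They are fixed polynomials of degree at most $2r+2$ in the at most $r(r+t)$ entries of $P,P',\xi_1,\dots,\xi_t$. By (F1), they have $(2M)^{O(r^3t^2)}$ zero patterns.

Multiplying the three counts proves (d). ∎

### Proof of Lemma 7 for p > 0

*Bounded coordinates.* Fix a 1-spanner $S$ of the $b_i$, independently of $(V,\Lambda)$. Thus $b_i=\sum_{l\in S}c_{il}b_l$ with $|c_{il}|\le1$.

Given an admissible pair, put $\lambda=\Lambda^{-1/p}$. For $l\in S$, let $v_l\in V$ be nearest to $a_l$. Then $N(\lambda(b_l-v_l))\le2^q$ by (1). Let $X$ be the matrix whose rows are these vectors $\lambda(b_l-v_l)$, followed by a normalized Auerbach basis of $V$ padded with zero vectors to $k$ rows. It has at most $r$ rows, and
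$$\lambda(b_i+V)=\{(c_i,u)X:u\in\mathbb R^k\},\qquad g_i=\min_uN\big(\lambda e_i+(c_i,u)X\big).$$

Let $\rho=(2r+4)^{q/p}$. At a minimizer $u$, inequality (1) gives
$$N\big((0,u)X\big)\le(r+2)^{q-1}(2+r2^q)\le\rho^p.$$
By Lemma 5 we may therefore restrict $u$ to $[-\rho,\rho]^k$.

Let $\pi_j$ be proportional to $1/n+\sum_l\varphi(X_{lj})$. The normalizing constant is at most $1+r2^q\le\rho^p$. So the entries of $\xi_j=\pi_j^{-1/p}X_{:,j}$ lie in $[-\rho,\rho]$. With $\omega_j=\lambda\pi_j^{-1/p}$ we have $\pi_j\varphi(\omega_je_{ij})=\mu_{ij}$, and
$$g_i=\kappa_i+\min_{u\in[-\rho,\rho]^k}\sum_j\pi_j\,\psi\big(\omega_je_{ij},\langle(c_i,u),\xi_j\rangle\big).\tag{3}$$
The second argument of $\psi$ is at most $\Gamma=r\rho^2$ in absolute value.

*Quantization.* We claim that there are $R\ge\Gamma$ and $\gamma\in(0,1)$, with $R,1/\gamma\le\mathrm{poly}(r/\eta)$, such that $Q=Q_{\gamma,R}$ satisfies
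$$|\psi(e,y)-\psi(Q(e),y')|\le\eta\,(1+\varphi(e))\tag{4}$$
for all real $e$, whenever $|y|,|y'|\le\Gamma$ and $|y-y'|\le2r\rho\gamma$.

Put $\theta=\min(p,1)$. On any interval $[-T,T]$ we have $|\varphi(x)-\varphi(x')|\le qT^{q-1}|x-x'|^\theta$.

- If $|e|>R$, then $Q(e)=0$, and the left side of (4) is at most
$$\varphi(e)\big(|\varphi(1+y/e)-1|+\varphi(y'/e)\big)\le\varphi(e)\,(q2^{q-1}+1)(\Gamma/R)^\theta.$$
Choose $R$ to make this at most $\eta\varphi(e)$.
- If $|e|\le R$, the left side is at most $2q(2R)^{q-1}(3r\rho\gamma)^\theta$. Choose $\gamma$ to make this at most $\eta$.

This proves the claim. Applying $Q$ coordinatewise to vectors, define
$$Y_i=\gamma\mathbb Z^k\cap[-\rho,\rho]^k,\qquad h_i(j,e,u)=\psi\big(Q(\omega_je),\langle(c_i,u),Q(\xi_j)\rangle\big).$$
Then $|h_i|\le(2R)^p$. We check the four properties.

(a) The map $Q$ sends the cube onto $Y_i$. Replacing $u,\xi_j$ by $Q(u),Q(\xi_j)$ changes the inner product in (3) by at most $2r\rho\gamma$. By (4), the two minima differ by at most $\eta\sum_j(\pi_j+\mu_{ij})\le2\eta$.

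(b) The difference is zero unless $Q(\omega_je_{ij})\ne0$. In that case $\pi_j\le\gamma^{-p}\mu_{ij}$. So $H\ge2(2R/\gamma)^p$ suffices.

(c) We have $|Y_i|\le(2\rho/\gamma+1)^k\le2^H$.

(d) The vector (2) is determined by the vectors $Q(\xi_{j_s})$ and $(Q(\omega_{j_s}f_{s,i}))_i$ for $s\le t$. By (F3), there are at most $\big((2\rho/\gamma+1)^rM(R/\gamma+2)\big)^t$ possibilities. ∎

### Proof of Proposition 6

Apply Lemma 7 with $\eta=\delta/40$, and put $K=H/\eta$. Choose $t=\mathrm{poly}(H/\eta)$ so that the bound in (F2), with $\Pi=(t+1)^H$, is at most $\eta$. Let $\ell=\lceil10Kt\rceil$.

**A random codebook.** Let $\nu$ be the distribution on $[n]$ with $\nu_j$ proportional to $\sum_iw_iz_j\varphi(e_{ij})$. If all $e_i$ vanish, let $\nu$ be uniform. This distribution does not depend on $(V,\Lambda)$. For every admissible pair,
$$\frac1M\sum_i\mu_{ij}\le\nu_j,\tag{5}$$
because the left side is proportional to $\nu_j$ and sums over $j$ to at most 1.

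Draw a pool $\mathcal P$ of $t\ell$ independent samples from $\nu$, arranged in $t$ blocks of length $\ell$. Let $\mathcal C(\mathcal P)$ consist of all sums of

- a vector $(Q_{\eta,1}(\kappa_i))_i$ arising from some admissible pair, and
- a vector of the form (2), where each $f_s$ is either zero or a column $(e_{ij})_i$ with $j\in\mathcal P$.

By (F3) and (d),
$$|\mathcal C(\mathcal P)|\le W:=M(1/\eta+2)\,(t\ell+1)^t\,(2M)^{Ht^2}.$$
We show that each fixed profile $g$ is within $20\eta$ of $\mathcal C(\mathcal P)$ with probability at least $1/2$.

**Estimating one profile.** Fix an admissible pair with profile $g$, and let $J=\{j:\pi_j>K\nu_j\}$. Then $\nu(J)\le1/K$. Put $e'_{ij}=0$ for $j\in J$, and $e'_{ij}=e_{ij}$ otherwise. For independent $j_1,\dots,j_t\sim\pi$, define
$$\hat g_i=Q_{\eta,1}(\kappa_i)+\min_{y\in Y_i}\frac1t\sum_sh_i(j_s,e'_{ij_s},y).$$
There are four contributions to $\mathbb E\|g-\hat g\|$.

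1. Rounding $\kappa_i$ contributes at most $\eta$.
2. Property (a) contributes at most $2\eta$.
3. By (b) and (5), replacing $e$ by $e'$ contributes at most $\frac HM\sum_i\sum_{j\in J}\mu_{ij}\le H\nu(J)\le\eta$.
4. By (c) and (F2), sampling contributes at most $\eta$.

By Markov's inequality, $\|g-\hat g\|\le20\eta$ with probability at least $3/4$.

**Drawing the sample from the pool.** Let $\beta=1-\pi(J)$. Generate each $j_s$ as follows. With probability $1-\beta$, draw it from $\pi$ conditioned on $J$. Otherwise scan block $s$ of the pool, accept each element $j\notin J$ with probability $\pi_j/(K\nu_j)\le1$, and take the first accepted element. If none is accepted, make a fresh draw from $\pi$ conditioned on the complement of $J$.

Each scanned element is accepted with probability $\beta/K$. An accepted element has the law of $\pi$ conditioned on the complement of $J$. So the $j_s$ are independent with law $\pi$. The probability that some fresh draw is needed is at most
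$$t\beta e^{-\beta\ell/K}\le tK/\ell\le1/10.$$
If none is needed, every $j_s$ lies in $J$ or in $\mathcal P$, and then $\hat g\in\mathcal C(\mathcal P)$. Thus $g$ is within $20\eta$ of $\mathcal C(\mathcal P)$ with probability at least $3/4-1/10>1/2$.

**Packing.** Take any finite set of profiles with pairwise distances greater than $\delta=40\eta$. For some pool, at least half of them are within $20\eta$ of a codeword. No codeword serves two of them, so the set has at most $2W$ elements. A maximal such set is the required $\mathcal N$. ∎

## 4. Constructing the coreset

A *split* of an instance with $m$ rows consists of a subspace $B$ of dimension at most $8k$ and vectors $b_i\in B$ such that
$$w_iN(a_i-b_i)\le\mathrm{poly}(k)\,\mathrm{OPT}/m\qquad\text{for at least }m/2\text{ rows}.$$
Call an instance *narrow* if $n\le8k$. A narrow instance has the trivial split $B=\mathbb F^n$, $b_i=a_i$.

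We first prove Theorem 3 assuming that splits can be found, which settles the narrow case. The narrow case gives a regression algorithm, and regression gives splits in general.

### 4.1 From splits to coresets

**Lemma 8 (halving).** There is a constant $c>0$ with the following property. Let $m\ge64k$ and $0<\zeta\le1/2$. Given a split, we can compute in polynomial time weights $w_i'\in\{0,w_i,2w_i\}$, at most $7m/8$ of them nonzero. With probability at least $1-\zeta$, they preserve $\mathrm{cost}(V)$, for all $V$ of dimension at most $k$, up to relative error
$$\mathrm{poly}(k)\,m^{-c}\log(1/\zeta).$$

*Proof.* Put $e_i=a_i-b_i$. Let $I_0$ be the $\lceil m/2\rceil$ rows with smallest $w_iN(e_i)$. Repeat the following $\lfloor m/(32k)\rfloor\ge m/(64k)$ times: find a 2-spanner of the remaining vectors $b_i$, $i\in I_0$, and remove it. Each spanner has at most $8k$ elements, so the set $I$ of remaining rows has size $M\ge m/4$.

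For $i\in I$, every removed spanner $S$ and every $V$, inequality (1) gives
$$w_iD(b_i,V)\le2(8k)^{q-1}\sum_{l\in S}w_lD(b_l,V).$$
If $\dim V\le k$, then $\mathrm{OPT}\le\mathrm{cost}(V)$, and so
$$\sum_{l\in I_0}w_lD(b_l,V)\le2^{q-1}\Big(\mathrm{cost}(V)+\sum_{l\in I_0}w_lN(e_l)\Big)\le\mathrm{poly}(k)\,\mathrm{cost}(V).$$
Averaging over the disjoint spanners gives $w_iD(b_i,V)\le\mathrm{poly}(k)\,\mathrm{cost}(V)/m$. By (1), a bound of the same form holds for $w_iD(a_i,V)$.

Hence, when $\mathrm{cost}(V)>0$, the pair $(V,\Lambda)$ is admissible for $I$ with $r=9k$ and $\Lambda=\mathrm{poly}(k)\,\mathrm{cost}(V)/m$. When $\mathrm{cost}(V)=0$, every reweighting preserves it.

Choose independent uniform signs $\sigma_i$ for $i\in I$, and set $w_i'=(1+\sigma_i)w_i$. Leave the other weights unchanged. If most signs are positive, reverse them all, so that at least $m/8$ rows are deleted. Reversal does not affect the absolute change in cost. That change is $\Lambda|\sum_i\sigma_ig_i|$, where $g$ is the profile of $(V,\Lambda)$.

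Take $\mathcal N$ from Proposition 6 with $\delta=m^{-1/(2C_0)}$, so that $\ln|\mathcal N|\le\mathrm{poly}(k)\sqrt m\,\ln(2m)$. By Hoeffding's inequality and a union bound over $\mathcal N$, with probability at least $1-\zeta$ every profile satisfies
$$\Big|\sum_i\sigma_ig_i\Big|\le\delta m+\sqrt{2m\ln(2|\mathcal N|/\zeta)}.$$
Multiplying by $\Lambda$ proves the lemma. ∎

**Proof of Theorem 3, given splits.** Assume that a split of an instance with $m'$ rows can be found, with failure probability $\zeta$, in time $n\cdot\mathrm{poly}(m',k,\tau,\log(n/\zeta))$. For a large constant $C$, put
$$s_1=\lceil(2k\log_2(2m)/\varepsilon)^C\rceil,\qquad s_2=\lceil(2k/\varepsilon)^C\rceil.$$

*Phase 1.* While at least $2s_1$ rows remain, partition them into blocks with sizes in $[s_1,2s_1)$. Split and halve each block, with $\zeta=1/m$. Costs add over blocks, so one round has relative error at most $\mathrm{poly}(k)s_1^{-c}\log m$. There are $O(\log m)$ rounds, and their errors sum to at most $\varepsilon/4$. At most $8m/s_1$ blocks are processed in total, so the failure probability is $O(1/s_1)$.

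*Phase 2.* While the number $m'$ of remaining rows exceeds $s_2$, split and halve the whole instance, with $\zeta=1/m'$. The values of $m'$ decrease geometrically. So the errors sum to at most $\mathrm{poly}(k)s_2^{-c/2}\le\varepsilon/4$, and the failure probabilities sum to $O(1/s_2)$.

At most $s_2$ rows remain, and the errors compound to a factor $1\pm\varepsilon$. There are $O(m)$ halving steps, each on fewer than $2s_1$ rows. The matrix entries never change, and the weights gain only $O(\log m)$ bits. This gives the stated time. ∎

Theorem 3 is now proved for narrow instances.

### 4.2 Regression

**Lemma 9.** Given $a\in\mathbb F^n$ and a basis of a subspace $B$ of dimension $r$, we can find $b\in B$ with either of the following guarantees, with probability at least $1-\zeta$.

1. $N(a-b)\le\mathrm{poly}(r)\,D(a,B)$, in time $n\cdot\mathrm{poly}(r,\tau,\log(n/\zeta))$.
2. $N(a-b)\le(1+\varepsilon)D(a,B)$, in time $2^{\mathrm{poly}(r/\varepsilon)}\,n\cdot\mathrm{poly}(\tau,\log(n/\zeta))$.

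For $p=0$, the output lies in the field generated by the input entries.

*Proof.* Assume $r\ge1$. Let $\xi_j\in\mathbb F^r$ be column $j$ of the basis matrix. Consider the narrow instance with rows $\chi_j=(\xi_j,a_j)\in\mathbb F^{r+1}$, row weights $z_j$, unit column weights and target rank $r$.

For $\alpha\ne0$, the distance $D$ from $\chi$ to the hyperplane $\langle\alpha,\cdot\rangle=0$ equals $d_\alpha\varphi(\langle\alpha,\chi\rangle)$, for some $d_\alpha>0$ independent of $\chi$. This holds because the quotient by the hyperplane is one-dimensional. The narrow case of Theorem 3 therefore gives weights $z_j'$, supported on $n'=\mathrm{poly}(r/\varepsilon)$ coordinates, such that
$$N'(x):=\sum_jz'_j\varphi(x_j)=(1\pm\varepsilon/10)N(x)\qquad\text{for all }x\in B+\mathbb Fa.$$
For part 1, use $\varepsilon=1/2$. Let $b^*$ minimize $N'(a-\cdot)$ over $B$.

Find a 2-spanner $S$ of the retained $\xi_j$, with weights $z_j'$. The map $y\mapsto y_S$ is a bijection from $B$ to $\mathbb F^S$, and (1) gives
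$$N'(y)\le2n'r^{q-1}\sum_{l\in S}z_l'\varphi(y_l)\qquad(y\in B).\tag{6}$$
Let $b\in B$ agree with $a$ on $S$. Applying (6) to $b-b^*$ gives $N'(b-b^*)\le2n'r^{q-1}N'(a-b^*)$. Hence
$$\Delta:=N'(a-b)\le\mathrm{poly}(r/\varepsilon)\,N'(a-b^*).$$
This proves part 1.

For part 2 with $p=0$, try to solve every subset of the $n'$ retained equations $b_j=a_j$. The best solution minimizes $N'(a-\cdot)$ exactly.

For part 2 with $p>0$, we may assume $\Delta>0$. Since $N'(b^*-b)\le2^q\Delta$, coordinate $l\in S$ of $b^*-b$ is at most $2^{q/p}(\Delta/z_l')^{1/p}$ in absolute value. Cover this range by a grid whose rational step lies between $\gamma/2$ and $\gamma$ times $(\Delta/z_l')^{1/p}$.

This gives $O(1/\gamma)^r$ vectors $y\in B$. By (6), one of them satisfies $N'(b^*-b-y)\le2n'r^q\gamma^p\Delta$. For a suitable $1/\gamma=\mathrm{poly}(r/\varepsilon)$, the triangle inequality for $(N')^{1/q}$ gives $N'(a-b-y)\le(1+\varepsilon/4)N'(a-b^*)$. Return the best vector $b+y$.

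In both parts, repeat $O(\log(1/\zeta))$ times and keep the best answer. ∎

### 4.3 Finding a split

Choose $i_1,\dots,i_{8k}$ independently and uniformly from $[m]$. Let $B$ be the span of the corresponding rows.

For the analysis, let $i_0$ be a further uniform index. Let $L$ be an optimal matrix, with rows $L_i$, and put $\mathrm{err}_i=w_iN(a_i-L_i)$. Among the positions $0,\dots,8k$, choose a uniformly random 1-spanner of the vectors $L_{i_s}$ with weights $w_{i_s}$. It has at most $k$ elements. By symmetry, it contains position 0 with probability less than $1/8$.

If it does not, then $L_{i_0}=\sum_{s\ge1}c_sL_{i_s}$, with at most $k$ nonzero coefficients and $w_{i_0}\varphi(c_s)\le w_{i_s}$. Thus
$$a_{i_0}-\sum_sc_sa_{i_s}=(a_{i_0}-L_{i_0})-\sum_sc_s(a_{i_s}-L_{i_s}),$$
and (1) gives
$$w_{i_0}D(a_{i_0},B)\le(k+1)^{q-1}\sum_{s=0}^{8k}\mathrm{err}_{i_s}.$$
By Markov's inequality, the last sum is at most $8(8k+1)\mathrm{OPT}/m$ with probability at least $7/8$.

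So the expected fraction of rows with $w_iD(a_i,B)>8(8k+1)(k+1)^{q-1}\mathrm{OPT}/m$ is at most $1/4$. With probability at least $1/2$, that fraction is at most $1/2$. In that event, applying Lemma 9(1) to every row gives a split.

Repeat $O(\log(1/\zeta))$ times, and keep the trial in which the $\lceil m/2\rceil$-th smallest value of $w_iN(a_i-b_i)$ is least. Give the regression calls total failure probability $\zeta/2$. The time is $n\cdot\mathrm{poly}(m,k,\tau,\log(n/\zeta))$, as assumed in Section 4.1.

This completes the proof of Theorem 3. If running time is ignored, the argument applies to every real $p\ge0$ and to arbitrary entries and weights. ∎

## 5. The algorithms

### 5.1 Reduction to a small submatrix

Apply Theorem 3 to the rows of $A$. Then apply it to the transpose of the resulting weighted instance. We obtain a weighted submatrix of $A$ with at most $s=\mathrm{poly}(k/\varepsilon)$ rows and columns, where we take $s>k$. Call it the *kernel*.

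Solutions lift through each reduction. Suppose $L'$ is an $\alpha$-approximation for a row coreset of an instance, and let $V$ be the row space of $L'$. Using primes for the coreset, Theorem 3 gives
$$\mathrm{cost}(V)\le\frac{\mathrm{cost}'(V)}{1-\varepsilon}\le\frac{\alpha\,\mathrm{OPT}'}{1-\varepsilon}\le\alpha\,\frac{1+\varepsilon}{1-\varepsilon}\,\mathrm{OPT}.$$
Regress every row of the larger instance onto $V$, using Lemma 9 with some ratio $\beta$. The resulting matrix has rank at most $k$ and cost at most $\beta\,\mathrm{cost}(V)$.

Lifting twice turns an $\alpha$-approximation for the kernel into a matrix of rank at most $k$ that approximates $A$ with ratio
$$\alpha\beta^2\Big(\frac{1+\varepsilon}{1-\varepsilon}\Big)^2.\tag{7}$$
This takes $n$ regressions of length at most $s$, and $m$ regressions of length $n$. We give each failure probability $1/(100(m+n))$.

### 5.2 Proof of Theorem 1

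We find a $(1+O(\varepsilon))$-approximation for the kernel in time $2^{\mathrm{poly}(s/\varepsilon)}\mathrm{poly}(\tau,\log mn)$. Then we apply (7) with Lemma 9(2), and rescale $\varepsilon$. Below, $A$ and $\mathrm{OPT}$ refer to the kernel.

**The case $p=0$, over a fixed finite field.** Try all $|\mathbb F|^{2sk}$ pairs of factors.

**The case $p=0$, over $\mathbb R$ or $\mathbb C$.** For each of the at most $2^{s^2}$ sets $\Omega$ of entries, consider the quadratic system
$$\langle u_i,v_j\rangle=A_{ij}\quad((i,j)\in\Omega),\qquad u_i,v_j\in\mathbb F^k.$$
Over $\mathbb C$, separate real and imaginary parts.

We use the following standard result [BPR, Chapter 13]. A system of $h$ quadratic equations in $v$ real variables, with $\tau$-bit rational coefficients, can be decided in time $(2h)^{O(v)}\mathrm{poly}(\tau)$. If it is solvable, a solution is produced within the same time. Its coordinates are rational functions of a single real algebraic number of degree $2^{O(v)}$.

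A solvable $\Omega$ of maximum weight gives an exact optimum of the kernel. The lifting then stays in one number field of degree $2^{\mathrm{poly}(s)}$. Each of its two stages needs only linear algebra in dimension $O(k)$. So each field operation costs $2^{\mathrm{poly}(s)}\mathrm{poly}(\tau)$ bit operations.

**The case $p>0$.** Scale the rows and columns by rational approximations of the $p$-th roots of their weights. Up to a factor $1\pm\varepsilon$ in every cost, the kernel becomes unweighted. On matrices of this size, $\|\cdot\|_p$ and the Frobenius norm $\|\cdot\|_F$ agree within a factor $s^{C_1}$, for a constant $C_1$.

For a matrix $G$, project its rows orthogonally onto the span of each set of at most $k$ rows. Let $P(G)$ be the result nearest to $G$ in Frobenius norm. It is rational when $G$ is, and by [DRVW],
$$\|G-P(G)\|_F\le\sqrt{k+1}\,\min_{\operatorname{rank}L\le k}\|G-L\|_F.$$

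If $P(A)=A$, we are done. Otherwise take a rational $\sigma$ within a factor 2 of $\|A-P(A)\|_F$. Then, for a constant $C_2$,
$$s^{-C_2}\sigma\le\mathrm{OPT}^{1/p}\le s^{C_2}\sigma.$$
Enumerate all matrices $E$ whose entries are multiples of $\gamma\sigma$ in $[-s^{C_2}\sigma,s^{C_2}\sigma]$. Return the matrix $P(A-E)$ of least $\ell_p$ cost.

Let $L^*$ be optimal. Some $E$ is entrywise within $\gamma\sigma$ of $A-L^*$, so that $\|A-E-L^*\|_F\le s\gamma\sigma$. For this $E$,
$$\|P(A-E)-L^*\|_F\le(1+\sqrt{k+1})\,s\gamma\sigma.$$
For a suitable $1/\gamma=\mathrm{poly}(s/\varepsilon)$, this implies $\|P(A-E)-L^*\|_p^p\le\varepsilon^q\,\mathrm{OPT}$. By the triangle inequality, the cost of $P(A-E)$ is at most $(1+\varepsilon)^q\,\mathrm{OPT}$. The number of candidates is $(s/\varepsilon)^{O(s^2)}$. ∎

### 5.3 Proof of Theorem 2

Build the kernel with $\varepsilon=1/2$, so that $s=\mathrm{poly}(k)$. By (7) and Lemma 9(1), it suffices to find an $s^2$-approximation for the kernel in polynomial time.

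Sort its rows and columns by decreasing weight. For $\theta\ge0$, let $\Omega_\theta=\{(i,j):w_iz_j>\theta\}$. This set is a staircase: in row $i$ it is a prefix of length $n_i$, with $n_1\ge n_2\ge\cdots$. Minimum-rank completion of such patterns is classical [KW], and the following procedure solves it.

Process the rows in order. Call row $i$ *new* if its specified prefix is not a linear combination of the length-$n_i$ prefixes of the earlier new rows. Complete a new row with zeros. Complete any other row using the corresponding combination of the earlier new rows.

The resulting rank is at most the number of new rows. In every completion the new rows are linearly independent, since all the prefixes involved are specified. So this completion has minimum rank.

Find the least $\theta\in\{0\}\cup\{w_iz_j\}$ for which the entries in $\Omega_\theta$ have a completion of rank at most $k$, and return that completion. Its cost is at most $s^2\theta$.

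Let $\theta^*$ be the largest weight of an entry changed by an optimal solution, or $0$ if none is changed. That solution is a completion for $\Omega_{\theta^*}$. Hence $\theta\le\theta^*\le\mathrm{OPT}$.

All computed entries arise from a bounded number of nested linear systems of dimension $O(k)$. So bit lengths are polynomial on rational inputs. ∎

## 6. Limits

### The restriction to finite p is necessary

Exact $\ell_\infty$ approximation is NP-hard for rank one [GS]. We show that a constant gap appears at rank two, by a reduction from coloring.

**Proposition 10.** It is NP-hard to distinguish $\min_{\operatorname{rank}L\le2}\max_{i,j}|A_{ij}-L_{ij}|\le1$ from the case where this minimum exceeds $1.001$.

*Proof.* We reduce from 4-colorability. Given a graph, let $A'$ have entries $1.02$ on the diagonal, $-1$ on edges and $0$ elsewhere. Put
$$A=\begin{pmatrix}100I_2&0\\0&A'\end{pmatrix}.$$

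Suppose the graph is 4-colorable, and name the colors by the vectors in $\{\pm1\}^2$. Let $X$ consist of $100I_2$ followed by one row per vertex, holding its color. Then $L=XX^{\mathsf T}/100$ has rank 2 and error at most 1.

Conversely, suppose $L$ has rank at most 2 and error at most $1.001$. Its upper-left block is $G=100I_2+\Delta$ with $\|\Delta\|_{\mathrm{op}}\le2.002$. So $G$ is invertible, and $\|100G^{-1}-I_2\|_{\mathrm{op}}<0.021$.

Let $u_i$ and $v_j$ be the rows of the lower-left block and the columns of the upper-right block. They lie in $[-1.001,1.001]^2$. Since the rank is 2, the lower-right block has entries $L'_{ij}=u_i^{\mathsf T}G^{-1}v_j$. Hence
$$|100L'_{ij}-\langle u_i,v_j\rangle|<0.05.$$
On the diagonal $100L'_{ii}\ge1.9$, so $\langle u_i,v_i\rangle\ge1.85$. Therefore $u_i$ and $v_i$ have the same sign pattern, and all their coordinates exceed $0.84$ in absolute value.

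Color vertex $i$ by this sign pattern. If $i$ and $j$ have the same color, then $100L'_{ij}>2(0.84)^2-0.05>1$. An edge requires $100L'_{ij}\le0.1$. So the coloring is proper. ∎

### The exponential dependence in Theorem 1

For $p=0$, taking $\varepsilon<1/(mn)$ solves an NP-hard problem exactly [GV]. So the randomized Exponential Time Hypothesis excludes time $2^{(k/\varepsilon)^{o(1)}}\mathrm{poly}(mn\tau)$. For finite fields and for $p>2$, it also forces time $2^{k^{\Omega(1)}}$ at small constant $\varepsilon$ [BBB].

The *doubly* exponential lower bound of [BBB] is sometimes quoted for $\mathbb F_2$. It concerns a generalized problem that includes the Boolean semiring, and it does not conflict with Theorem 1.

### The polynomial ratio in Theorem 2

Take a $k$-dimensional code $C\subseteq\mathbb F^n$ and a target $y$. Form a matrix from $y$ and $n+1$ copies of each vector in a basis of $C$. Any matrix of rank at most $k$ with at most $n$ errors keeps a copy of each basis vector, so its row space is $C$. Hence $\mathrm{OPT}$ equals the Hamming distance from $y$ to $C$.

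Over $\mathbb F_2$, that distance is NP-hard to approximate within $n^{1/200}$ [OAI]. Since $k\le n$, the ratio in Theorem 2 is optimal over $\mathbb F_2$ up to the degree of the polynomial, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

## References

- [ABH] P. Anderson, A. Bakshi, S. Hopkins. Entrywise low-rank approximation and matrix $p\to q$ norms via global correlation rounding. arXiv:2604.22699, 2026.
- [AK] B. Awerbuch, R. Kleinberg. Online linear optimization and adaptive routing. *J. Comput. Syst. Sci.*, 2008.
- [BBB] F. Ban, V. Bhattiprolu, K. Bringmann, P. Kolev, E. Lee, D. Woodruff. A PTAS for $\ell_p$-low rank approximation. SODA 2019.
- [BKW] K. Bringmann, P. Kolev, D. Woodruff. Approximation algorithms for $\ell_0$-low rank approximation. NIPS 2017.
- [BPR] S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, 2006.
- [CFG] V. Cohen-Addad, C. Fan, S. Ghoshal, E. Lee, A. de Mesmay, A. Newman, T. C. Wang. A PTAS for $\ell_0$-low rank approximation: solving dense CSPs over reals. SODA 2024.
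- [CGK] F. Chierichetti, S. Gollapudi, R. Kumar, S. Lattanzi, R. Panigrahy, D. Woodruff. Algorithms for $\ell_p$ low-rank approximation. ICML 2017.
- [CLM] M. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, A. Sidford. Uniform sampling for matrix approximation. ITCS 2015.
- [DRVW] A. Deshpande, L. Rademacher, S. Vempala, G. Wang. Matrix approximation and projective clustering via volume sampling. *Theory of Computing*, 2006.
- [FGL] F. Fomin, P. Golovach, D. Lokshtanov, F. Panolan, S. Saurabh. Approximation schemes for low-rank binary matrix approximation problems. arXiv:1807.07156.
- [GS] N. Gillis, Y. Shitov. Low-rank matrix approximation in the infinity norm. arXiv:1706.00078.
- [GV] N. Gillis, S. Vavasis. On the complexity of robust PCA and $\ell_1$-norm low-rank matrix approximation. *Math. Oper. Res.*, 2018.
- [HJMR] P. Harsha, R. Jain, D. McAllester, J. Radhakrishnan. The communication complexity of correlation. *IEEE Trans. Inf. Theory*, 2010.
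- [HM] S. Har-Peled, S. Mazumdar. On coresets for $k$-means and $k$-median clustering. STOC 2004.
- [KW] M. Kaashoek, H. Woerdeman. Unique minimal rank extensions of triangular operators. *J. Math. Anal. Appl.*, 1988.
- [LMW] H. Lin, V. Mirrokni, D. Woodruff. Nearly optimal strong coresets for $\ell_p$ subspace approximation. arXiv:2608.26047, 2026.
- [MMWY] C. Musco, C. Musco, D. Woodruff, T. Yasuda. Active linear regression for $\ell_p$ norms and beyond. FOCS 2022.
- [MW] A. Mahankali, D. Woodruff. Optimal $\ell_1$ column subset selection and a fast PTAS for low rank approximation. SODA 2021.
- [OAI] OpenAI. Technical report, 2026, Chapter 7, Corollary 15; as quoted in *Mathematics and Efficiency of Song's CVP Hardness Reduction*, arXiv:2610.39211.
- [RBG] L. Rónyai, L. Babai, M. Ganapathy. On the number of zero-patterns of a sequence of polynomials. *J. Amer. Math. Soc.*, 2001.
- [VVWZ] A. Velingker, M. Vötsch, D. Woodruff, S. Zhou. Fast $(1+\varepsilon)$-approximation algorithms for binary matrix factorization. ICML 2023.
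- [VX] K. Varadarajan, X. Xiao. On the sensitivity of shape fitting problems. FSTTCS 2012.
- [WY] D. Woodruff, T. Yasuda. Ridge leverage score sampling for $\ell_p$ subspace approximation. arXiv:2407.03262; FOCS 2025.
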